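\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\cpc}{Cap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Capacity with a Gaussian Correction:\\ Stable Polynomials and Contingency Tables\\ up to a Simply Exponential Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

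\begin{document}
\maketitle

\begin{abstract}
We determine every coefficient of a real stable polynomial with non-negative coefficients in $n$ variables up to a factor of $6^n$, whatever its degree. The answer is the capacity divided by $\sqrt{\det(I+\Sigma)}$, where $\Sigma$ is the covariance matrix at the capacity minimizer. This closes the gap between the upper and lower bounds of the capacity method, which was unbounded already for fixed $n$, and it gives matching bounds on the probabilities of strongly Rayleigh distributions.

The same formula counts integer flows in arbitrary networks. In particular, the Gaussian estimate of Barvinok and Hartigan, once regularized, gives the number of $k\times\ell$ contingency tables within $6^{k+\ell}$ for all margins. The previous general estimates lost a factor $N^{O(k+\ell)}$, where $N$ is the sum of the entries.

The main new tool is an entropy inequality along the cuts of a tree. It holds for all Lorentzian polynomials, and so it also extends the simply exponential probability bounds of Gurvits, Klein and Leake from strongly Rayleigh distributions to all matroids.
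\end{abstract}

\section{Introduction}

Many counting problems ask for one coefficient $p_\kappa$ of a polynomial $p$ that is easy to evaluate. If the coefficients are non-negative, then $p_\kappa$ is at most the capacity $\cpc_\kappa(p)=\inf_{x>0}p(x)/x^\kappa$, which is the value of a convex program. Gurvits \cite{Gur08,Gur09} discovered that for real stable polynomials, and more generally for strongly log-concave ones, there is a converse:
\begin{equation}\label{eq:gurvits}
\cpc_\kappa(p)\prod_{i=1}^n\frac{\kappa_i^{\kappa_i}e^{-\kappa_i}}{\kappa_i!}\;\le\;p_\kappa\;\le\;\cpc_\kappa(p).
\end{equation}
Inequalities of this kind underlie bounds for permanents and mixed discriminants, and for contingency tables, integer flows and Kostka numbers \cite{BLP23,LM26,LZ26}.

The method also reaches probability. The algorithm of Karlin, Klein and Oveis Gharan for metric TSP \cite{KKO21} relies on lower bounds for the probability that several counts under a strongly Rayleigh distribution take prescribed values. Building on \cite{GL21}, Gurvits, Klein and Leake \cite{GKL24} bounded the capacity in terms of the expectations, and then used \eqref{eq:gurvits} to pass to probabilities. Their capacity bound is tight. They point out that the resulting coefficient bound need not be.

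The loss lies in \eqref{eq:gurvits} itself. Its two sides differ by about $\prod_i\sqrt{2\pi\kappa_i}$, and the truth can be at either end or far from both. For contingency tables the corresponding gap is about the product of all the margins \cite{BLP23}. So the basic question of the method has been open: how large is the ratio of a coefficient to its capacity?

We answer this question up to a constant factor per variable. We prove:
\begin{enumerate}
\item a formula for every coefficient of a real stable polynomial, and so for every probability of a vector of strongly Rayleigh counts, that is correct within $6^n$;
\item the same formula for integer flows and contingency tables with arbitrary margins, with a deterministic simply exponential approximation algorithm for tables; and
\item a simply exponential probability bound from expectations alone for all Lorentzian polynomials, and in particular for all matroids.
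\end{enumerate}
The usual proofs of capacity inequalities remove the variables one at a time and pay a price that depends only on $\kappa_i$. We instead remove the cuts of a tree on the variables, and pay the entropy of each cut. For the polynomials in items 1 and 2 the covariance matrix is a graph Laplacian, and the matrix-tree theorem shows that some tree is nearly optimal.

We do not improve the approximation factor for metric TSP. That analysis uses only a few counts at a time, and for so few our constants are worse than those of \cite{GKL24}.

\section{Main Results}\label{sec:main}

Notation not explained here is collected in Section~\ref{sec:overview}. A random vector $X\in\Z_{\ge0}^n$ is \textbf{stable} if $\E[x^X]$ is a real stable polynomial. To define a \textbf{network vector}, take a finite directed multigraph on $\{0,1,\dots,n\}$ and independent integer random variables $Y_a$ on its arcs, each with a log-concave distribution. Then let $X_i$ be the outflow minus the inflow at vertex $i$, for $i\in[n]$.

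\begin{theorem}[Main probability bound]\label{thm:main}
Let $X\in\Z^n$ be a stable vector or a network vector, with covariance matrix $\Sigma$. Then
\[
\Prob[X=\alpha]\le\frac{6^n}{\sqrt{\det(I+\Sigma)}}\qquad\text{for all }\alpha\in\Z^n.
\]
If $\kappa=\E[X]$ is an integer vector, then also
\[
\Prob[X=\kappa]\ge\frac{6^{-n}}{\sqrt{\det(I+\Sigma)}}.
\]
\end{theorem}

The theorem needs no assumption on the degree, on the size of the variances or on the conditioning of $\Sigma$. It applies to every coefficient, because rescaling the variables moves the mean to any desired point. Write $\Sigma_\kappa$ for the covariance matrix of the rescaled distribution with mean $\kappa$. This is the Hessian of $t\mapsto\log p(e^t)-\kappa\cdot t$ at its minimum when the minimum is attained; Lemma~\ref{lem:typical} covers the general case. A \textbf{network polynomial} is a positive multiple of the Laurent polynomial $\E[x^X]$, for a network vector $X$ with bounded arc variables.

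\begin{corollary}[Main coefficient bound]\label{cor:coeff}
Let $p\in\R_{\ge0}[x_1,\dots,x_n]$ be real stable, or let $p$ be a network polynomial in $n$ variables. For every integer point $\kappa$ of the Newton polytope of $p$,
\[
6^{-n}\cdot\frac{\cpc_\kappa(p)}{\sqrt{\det(I+\Sigma_\kappa)}}\;\le\;p_\kappa\;\le\;6^{n}\cdot\frac{\cpc_\kappa(p)}{\sqrt{\det(I+\Sigma_\kappa)}}.
\]
\end{corollary}

An error exponential in $n$ is unavoidable for any estimate based on $\kappa$, the capacity and $\Sigma_\kappa$ (Example~\ref{ex:exp}).

The lower bounds come from the next theorem, which holds in much greater generality. We call $X$ a \textbf{DL vector} if, up to a shift and homogenization, its generating polynomial is denormalized Lorentzian. This class contains stable vectors, bounded network vectors and all vectors with a Lorentzian generating polynomial. Given a tree $\T$ on $\{0,\dots,n\}$ and an edge $e\in\T$, let $S_e\subseteq[n]$ be the component of $\T-e$ that avoids $0$. We write $X_S=\sum_{i\in S}X_i$, and $H$ for Shannon entropy.

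\begin{theorem}[Tree bound]\label{thm:tree}
Let $X\in\Z^n$ be a DL vector, let $\T$ be any tree on $\{0,\dots,n\}$, and let $\kappa\in\Z^n$. If
$\sum_{e\in\T}\big|\E[X_{S_e}]-\kappa_{S_e}\big|\le1-\epsilon$ with $\epsilon>0$, then
\[
\Prob[X=\kappa]\ge\exp\Big(-\frac1\epsilon\sum_{e\in\T}H(X_{S_e})\Big).
\]
In particular, if $\kappa=\E[X]$ then $\Prob[X=\kappa]\ge\prod_{e\in\T}e^{-H(X_{S_e})}$.
\end{theorem}

For $n=1$, Theorem~\ref{thm:main} is a known property of log-concave sequences; see \cite{BMM22}. Its analogue for log-concave densities on $\R^n$ combines an inequality of Fradelizi \cite{Fra97} with the solution of the slicing problem \cite{KL25}, and for linear images of independent variables with bounded densities the upper bound is in \cite{RV15}. We use none of these continuous results. They do not apply directly, since the Lorentzian condition does not make a coefficient array the restriction of a log-concave function. Here log-concavity up to a simply exponential factor is a consequence (Corollary~\ref{cor:logconcave}).

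\subsection{Application: Strongly Rayleigh Distributions and Matroids}

Let $A_1,\dots,A_n$ count the elements of a strongly Rayleigh random set in $n$ disjoint subsets of the ground set. Then $A$ is a stable vector. Suppose that $\kappa\in\Z_{\ge0}^n$ and $\epsilon>0$ satisfy
\begin{equation}\label{eq:exp}
\big|\E[A_S]-\kappa_S\big|\le1-\epsilon\qquad\text{for all }S\subseteq[n].
\end{equation}

\begin{theorem}[Cor.~5.12, Cor.~5.13 and Thm.~2.6 of \cite{GKL24}]\label{thm:gkl}
Under \eqref{eq:exp}, the generating polynomial $p$ of $A$ has $\cpc_\kappa(p)\ge\epsilon^n$, and $\Prob[A=\kappa]\ge\epsilon^n\prod_{\kappa_i>0}(e\sqrt{\kappa_i})^{-1}$.
\end{theorem}

We replace the product by the correct quantity for each individual distribution.

\begin{theorem}[Matching probability bounds]\label{thm:sr}
Under \eqref{eq:exp}, if $\Sigma$ is the covariance matrix of $A$, then
\[
\Big(\frac{\epsilon}{600\log(e/\epsilon)}\Big)^n\le\Prob[A=\kappa]\cdot\sqrt{\det(I+\Sigma)}\le6^n.
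\]
\end{theorem}

Hadamard's inequality gives $\det(I+\Sigma)\le\prod_i(\kappa_i+2)$, and the determinant can be smaller than this by an arbitrary factor.

Theorem~\ref{thm:gkl} is proved by productization \cite{GL21}, which uses real stability. We know of no earlier simply exponential bound of this type for general Lorentzian polynomials. Theorem~\ref{thm:tree} supplies one, with a worse dependence on $\epsilon$.

\begin{corollary}[All matroids]\label{cor:matroid}
Sample a basis of any matroid with probability proportional to the product of positive weights on its elements. Let $A_1,\dots,A_n$ count its elements in disjoint sets. If $\kappa\in\Z_{\ge0}^n$ and $\|\E[A]-\kappa\|_1\le1-\epsilon$ with $\epsilon>0$, then
\[
\Prob[A=\kappa]\ge\prod_{i=1}^n\big(19(\kappa_i+1)\big)^{-1/(2\epsilon)}.
\]
The same holds whenever some homogenization of $\E[x^A]$ is Lorentzian.
\end{corollary}

\subsection{Application: Contingency Tables and Integer Flows}

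Consider a network on $\{0,\dots,n\}$ with integer capacities $b_a$. The integer flows with net outflows $\kappa$ are counted by the coefficient of $x^\kappa$ in the network polynomial
\[
\prod_{a=(u,v)}\ \sum_{j=0}^{b_a}(x_u/x_v)^j,\qquad x_0=1.
\]
So Corollary~\ref{cor:coeff} counts them within $6^n$, regardless of the number of arcs and the size of the capacities and demands. This includes 0/1 matrices with given margins, orientations with given outdegrees, and the Kostant partition function of type A.

For contingency tables the formula is fully explicit. Let $r\in\Z_{>0}^k$ and $c\in\Z_{>0}^\ell$ both have sum $N$. Let $\CT(r,c)$ be the number of non-negative integer matrices with row sums $r$ and column sums $c$. Barvinok's \textbf{typical matrix} $Z$ is the non-negative real matrix with these margins that maximizes
\[
g(Z)=\sum_{i,j}\big((z_{ij}+1)\log(z_{ij}+1)-z_{ij}\log z_{ij}\big).
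\]
Barvinok \cite{Bar09} showed that $e^{g(Z)}$ is within $N^{O(k+\ell)}$ of $\CT(r,c)$. Br\"and\'en, Leake and Pak \cite{BLP23} reduced the factor to at most $\prod_{i\ge2}e(r_i+1)\prod_je(c_j+1)$. Barvinok and Hartigan \cite{BH10,BH12} proposed a Gaussian correction, and proved an asymptotic formula when $k$ and $\ell$ are comparable and all $z_{ij}$ have the same order. We show that this correction, with $I$ added to the covariance matrix, is right for all margins up to a simply exponential factor.

\begin{theorem}[Contingency tables]\label{thm:tables}
Let $n=k+\ell-1$. Let $\Sigma$ be the Laplacian of $K_{k,\ell}$ with edge weights $z_{ij}+z_{ij}^2$, with its last row and column deleted. Then
\[
6^{-n}\cdot\frac{e^{g(Z)}}{\sqrt{\det(I+\Sigma)}}\;\le\;\CT(r,c)\;\le\;6^{n}\cdot\frac{e^{g(Z)}}{\sqrt{\det(I+\Sigma)}}.
\]
Hence $\CT(r,c)$ can be approximated within $2^{O(k+\ell)}$ in deterministic time polynomial in $k$, $\ell$ and $\log N$.
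\end{theorem}

Barvinok \cite{Bar07} also proved that $\CT$ is log-concave in the margins up to a factor that grows with $N$. We remove that dependence.

\begin{corollary}[Approximate log-concavity]\label{cor:logconcave}
Let $p$ be as in Corollary~\ref{cor:coeff}. If $\kappa=\sum_s\lambda_s\alpha^s$ is a convex combination in which all $\lambda_s>0$ and $\kappa,\alpha^s\in\Z^n$, then
\[
p_\kappa\ge36^{-n}\prod_sp_{\alpha^s}^{\lambda_s}.
\]
The same inequality holds for $\CT$ as a function of the margins, with $n=k+\ell-1$.
\end{corollary}

\section{Technical Overview}\label{sec:overview}

\paragraph{Notation.}
Logarithms are natural. A polynomial is \textbf{real stable} if it has real coefficients and no zero with all coordinates in the open upper half-plane. A random set is \textbf{strongly Rayleigh} if its indicator vector is stable. A homogeneous polynomial $\sum q_\alpha x^\alpha$ is \textbf{denormalized Lorentzian} if $\sum q_\alpha x^\alpha/\alpha!$ is Lorentzian in the sense of \cite{BH20}; we allow the zero polynomial. All the facts about this class that we use are listed in Section~\ref{sec:treeproof}.

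A function $g:\Z\to\R_{\ge0}$ is \textbf{log-concave} if its support is an interval and $g(j)^2\ge g(j-1)g(j+1)$ for all $j$. Log-concavity is preserved by products, convolutions, reflections and pointwise limits. For finitely supported $f:\Z^n\to\R_{\ge0}$ and $m\in\R^n$, put
\[
\cpc_m(f)=\inf_{t\in\R^n}\sum_\alpha f(\alpha)e^{t\cdot(\alpha-m)}.
\]
We identify a Laurent polynomial with its coefficient function. A \textbf{tilt} of $f$ is a probability distribution proportional to $f(\alpha)e^{t\cdot\alpha}$. The following standard fact is proved in Appendix~\ref{app:typical}.

\begin{lemma}\label{lem:typical}
Let $m$ lie in the convex hull of the support of $f$, and let $\Phi$ be the smallest face containing $m$. There are $t\in\R^n$ and a distribution $\nu$ with mean $m$ such that
\[
\nu(\alpha)=f(\alpha)e^{t\cdot(\alpha-m)}/\cpc_m(f)\quad\text{on }\Phi,\qquad\nu=0\quad\text{off }\Phi.
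\]
Moreover, $\nu$ is a limit of tilts of $f$, and $\log\cpc_m(f)=\E_\nu[\log f]+H(\nu)$.
\end{lemma}

We call $\nu$ the \textbf{typical distribution} of $f$ at $m$, and $\Sigma_m$ denotes its covariance matrix.

For symmetric weights $w_{uv}\ge0$ on pairs of vertices, $w(\delta S)$ is the weight of the cut around $S$, and $d_v=w(\delta\{v\})$. We write $\tau(w)=\sum_T\prod_{e\in T}w_e$, summed over spanning trees. The weights $w/uv$ arise by merging $u$ and $v$ and adding parallel weights, and $w-v$ arises by deleting $v$. If $\tau(w)>0$ and a spanning tree $T$ is drawn in proportion to its weight, then
\begin{equation}\label{eq:ust}
\Prob[uv\in T]=\frac{w_{uv}\,\tau(w/uv)}{\tau(w)},\qquad\Prob[v\text{ is a leaf of }T]=\frac{d_v\,\tau(w-v)}{\tau(w)}.
\end{equation}

\paragraph{Conceptual strategy.}
The lower bound passes through the following quantities:
\begin{center}
probability of the mean $\ \Longrightarrow\ $ entropies of tree cuts $\ \Longrightarrow\ $ cut weights $\ \Longrightarrow\ $ determinant.
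\end{center}
The upper bound is an anti-concentration inequality, with one proof for stable vectors and another for networks.

\subsection{Conceptual Strategy, in More Detail}

\paragraph{Step 1: Localize along a tree.}
For any tree, the sums $X_{S_e}$ are integer coordinates for $X$. We show that each of them stays log-concave after reweighting by arbitrary log-concave functions of all the others. We first reweight every coordinate by its own distribution, which costs its entropy. We then replace these weights by point masses, one at a time, at no further cost in capacity.

\paragraph{Step 2: Choose the tree.}
The exponential of the entropy of $X_S$ is at most a constant times $\sqrt{1+\Var X_S}$. For stable and network vectors, $\Var X_S$ is the cut function of a weighted graph. A contraction argument finds a tree whose cut weights have product at most $2^n$ times the weighted number of spanning trees, and that number is a determinant.

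\paragraph{Step 3: Upper bound for stable vectors.}
Stability gives a zero-free strip for the moment generating function in every direction. This forces Gaussian decay of the characteristic function on a cube whose side does not depend on $n$, and a Fourier argument finishes the proof.

\paragraph{Step 4: Upper bound for network vectors.}
Characteristic functions of uniform and geometric variables decay too slowly for Step 3. We use deletion and contraction instead. The induction works because a random spanning tree always has a likely edge or a likely leaf.

\subsection{Example: The Univariate Case}

For $m\in\R$, let $\omega_m$ be the distribution on $\{\lfloor m\rfloor,\lceil m\rceil\}$ with mean $m$.

\begin{lemma}\label{lem:uni}
Let $a$ be log-concave with finite support, and let $\gamma$ be a probability distribution on $\Z$. Then $\cpc_m(a\gamma)\le\cpc_m(a\omega_m)$ for all $m\in\R$.
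\end{lemma}
\begin{proof}
If $m$ is outside the convex hull of the support of $a$, the left side is $0$. Otherwise let $\log\bar a$ be the value at $m$ of the piecewise linear interpolation of $\log a$. By concavity there is $s$ with $a(j)e^{s(j-m)}\le\bar a$ for all $j$, so $\cpc_m(a\gamma)\le\bar a$. The AM-GM inequality with weights $\omega_m$ gives $\cpc_m(a\omega_m)\ge\bar a$.
\end{proof}

Suppose that $X$ has distribution $a$ and integer mean $m$, and take $\gamma=a$. Then $\cpc_m(a\omega_m)=\Prob[X=m]$, while Jensen's inequality gives $\cpc_m(a\gamma)\ge e^{-H(X)}$. This is the case $n=1$, $\epsilon=1$ of Theorem~\ref{thm:tree}, in a form that can be iterated.

\section{Proofs of the Applications}

In this section we assume Theorems~\ref{thm:main} and \ref{thm:tree}. We also use Lemmas~\ref{lem:laplace} and \ref{lem:strip}. All four are proved in Section~\ref{sec:proofs}, independently of this section.

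\subsection{Coefficients}

\begin{proof}[Proof of Corollary~\ref{cor:coeff}]
Let $\nu$ be the typical distribution of $p$ at $\kappa$. If $p$ is real stable then so are its tilts, and $\nu$ is stable by Hurwitz's theorem. If $p$ is a network polynomial, a tilt multiplies the distribution of $Y_{(u,v)}$ by $e^{(t_u-t_v)j}$, where $t_0=0$. The arc variables stay independent and log-concave with the same finite supports. Passing to a subsequence along which their distributions converge, we see that $\nu$ is the distribution of a network vector. In both cases $p_\kappa=\cpc_\kappa(p)\nu(\kappa)$, and we apply Theorem~\ref{thm:main} to $\nu$.
\end{proof}

Comparing the two bounds of Theorem~\ref{thm:main} for this $\nu$ gives
\begin{equation}\label{eq:mode}
\nu(\kappa)\ge36^{-n}\,\nu(\alpha)\qquad\text{for all }\alpha\in\Z^n.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:logconcave} for polynomials]
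We may assume that all $p_{\alpha^s}>0$. Then all $\alpha^s$ lie in the smallest face of the Newton polytope containing $\kappa$. By \eqref{eq:mode}, $\nu(\kappa)\ge36^{-n}\prod_s\nu(\alpha^s)^{\lambda_s}$. Substitute the formula of Lemma~\ref{lem:typical}; the capacity and the exponential factors cancel.
\end{proof}

\subsection{Strongly Rayleigh Distributions and Matroids}

\begin{proof}[Proof of Theorem~\ref{thm:sr}]
The upper bound is in Theorem~\ref{thm:main}. Let $\mu$ be the distribution of $A$ and let $m=\E[A]$. By Theorem~\ref{thm:gkl},
\[
D:=-\log\cpc_\kappa(\mu)\le n\log(1/\epsilon).
\]
In particular $\kappa$ is in the convex hull of the support of $\mu$. Let $Y$ have the typical distribution $\nu$ of $\mu$ at $\kappa$. By Lemma~\ref{lem:typical}, $D$ is the relative entropy of $\nu$ with respect to $\mu$. Since $\max_\alpha\nu(\alpha)\ge e^{-H(Y)}$, \eqref{eq:mode} gives
\begin{equation}\label{eq:srstep}
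\mu(\kappa)=e^{-D}\nu(\kappa)\ge\epsilon^n\,36^{-n}e^{-H(Y)}.
\end{equation}
It remains to bound $H(Y)$ in terms of the original covariance $\Sigma$. Let
\[
B=(I+\Sigma)^{-1/2}=\frac1{\sqrt\pi}\int_0^\infty s^{-1/2}e^{-s}e^{-s\Sigma}\,ds.
\]
By Lemma~\ref{lem:laplace}, $\Sigma$ has non-positive off-diagonal entries and non-negative row sums. So each $e^{-s\Sigma}$, and hence $B$, is a symmetric non-negative matrix with row sums at most $1$.

For $\xi\in\{\pm\frac12\}^n$, the vector $\theta=B\xi$ has $\|\theta\|_\infty\le\frac12$ and $\theta^\top\Sigma\theta\le n/4$. Lemma~\ref{lem:strip} gives $\E[e^{\theta\cdot(A-m)}]\le e^{n/2}$. Summing over $\xi$,
\[
\E\big[e^{\frac12\|B(A-m)\|_1}\big]\le2^ne^{n/2}.
\]
The inequality $\E_\nu[F]\le D+\log\E_\mu[e^F]$ now yields $\E\|B(Y-m)\|_1\le2D+(2\log2+1)n$.

Let $U$ be uniform on $[-\frac12,\frac12]^n$ and independent of $Y$, and put $W=B(Y+U-m)$. Since $\E\|BU\|_1\le n/4$, we have $\E\|W\|_1\le3n\log(e/\epsilon)$. The differential entropy of $W$ is $H(Y)+\log\det B$. Comparison with a product of Laplace densities bounds it by $n\log(2e\,\E\|W\|_1/n)$. Hence
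\[
e^{H(Y)}\le\big(6e\log(e/\epsilon)\big)^n\sqrt{\det(I+\Sigma)}.
\]
Insert this in \eqref{eq:srstep} and use $216e<600$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matroid}]
The basis generating polynomial of a matroid is Lorentzian, and non-negative linear substitutions preserve this property \cite{BH20}. So $p=\E[x^A]$ has a Lorentzian homogenization, in which $x_0$ records the elements outside the $n$ sets. Thus $A$ is a DL vector. Lorentzian polynomials are log-concave on the positive orthant \cite{BH20}, and the inequality $\partial_i^2\log p(\mathbf1)\le0$ says that $\Var A_i\le\E[A_i]$. Also $\E[A_i]\le\kappa_i+1$.

Every integer random variable $V$ satisfies
\begin{equation}\label{eq:massey}
e^{2H(V)}\le2\pi e\big(\Var V+\tfrac1{12}\big),
\end{equation}
as one sees by adding a uniform variable on $[0,1]$ and comparing with a Gaussian. Therefore $e^{2H(A_i)}\le19(\kappa_i+1)$. Apply Theorem~\ref{thm:tree} to the star centered at $0$.
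\end{proof}

\subsection{Contingency Tables}

\begin{proof}[Proof of Theorem~\ref{thm:tables}, and of Corollary~\ref{cor:logconcave} for tables]
We use the geometric representation of \cite{BH10}. Some matrix with margins $(r,c)$ is positive, and the summands of $g$ have infinite slope at $0$. So $Z$ is positive, and the Lagrange conditions give $\log(1+1/z_{ij})=a_i+b_j$ for some vectors $a,b$. Let the $Y_{ij}$ be independent geometric variables with means $z_{ij}$, and thus with variances $z_{ij}+z_{ij}^2$. A table $M$ with any margins $(r',c')$ has
\[
\Prob[Y=M]=\exp\Big(-\sum_{i,j}\log(1+z_{ij})-a\cdot r'-b\cdot c'\Big)=e^{-g(Z)-a\cdot(r'-r)-b\cdot(c'-c)}.
\]
View $Y_{ij}$ as a flow from row $i$ to column $j$, with the last column as vertex $0$. The resulting network vector $X\in\Z^n$ determines all the margins of $Y$. It has covariance $\Sigma$, and its mean is the integer vector corresponding to $(r,c)$. So
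\[
\Prob\big[X=\E[X]\big]=\CT(r,c)\,e^{-g(Z)},
\]
and Theorem~\ref{thm:main} gives the estimate. It also gives \eqref{eq:mode} for the distribution of $X$, and approximate log-concavity follows as before because the exponent above is affine in $(r',c')$. (A margin that is zero in the convex combination is zero in every term, and can be deleted.)

For the algorithm, $g$ is strongly concave with modulus $1/(N(N+1))$ on the transportation polytope. The ellipsoid method \cite{GLS88} maximizes it to additive error $\eta$ in time polynomial in $k,\ell,\log N$ and $\log(1/\eta)$. This locates $Z$ within Euclidean distance $\sqrt{2\eta N(N+1)}$. For $\eta=(k\ell N)^{-O(1)}$ small enough, we obtain $g(Z)$ within $1$ and $\Sigma$ within $\frac12$ in operator norm. The latter determines $\det(I+\Sigma)$ within $2^n$.
\end{proof}

\section{Proofs of the Main Bounds}\label{sec:proofs}

\subsection{Localization along a Tree}\label{sec:treeproof}

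We use the following known facts. All polynomials in them have non-negative coefficients, and DL stands for denormalized Lorentzian.
\begin{enumerate}
\item[(F1)] The homogenization of a real stable polynomial is real stable \cite[Thm.~4.5]{BBL09}. Homogeneous real stable polynomials are Lorentzian, and Lorentzian polynomials are DL \cite[Prop.~2.2, Cor.~3.7]{BH20}.
\item[(F2)] $\sum_jg(j)x^jy^{d-j}$ is DL if and only if its coefficient sequence is log-concave \cite[Ex.~2.26]{BH20}.
\item[(F3)] Products of Lorentzian polynomials are Lorentzian, and products of DL polynomials are DL \cite[Cor.~2.32, Cor.~3.8]{BH20}.
\item[(F4)] Setting two variables equal in a DL polynomial gives a DL polynomial \cite[Lem.~4.8]{BLP23}.
\item[(F5)] A homogeneous linear operator on polynomials of degree at most $d$ in each $x_j$ preserves the Lorentzian property if it maps $\prod_j(x_j+y_j)^d$ to a Lorentzian polynomial in $(x,y)$ \cite[Thm.~3.2]{BH20}.
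\end{enumerate}
Stable vectors are DL by (F1). A network vector with all $|Y_a|\le R$ is DL by (F2) and (F3), since after a shift its homogenized generating polynomial is
\[
\prod_{a=(u,v)}\sum_{|j|\le R}\Prob[Y_a=j]\,x_u^{R+j}x_v^{R-j}.
\]

\begin{lemma}\label{lem:mult}
If $\sum q_\alpha x^\alpha$ is DL and $g$ is log-concave, then $\sum g(\alpha_v)q_\alpha x^\alpha$ is DL for each variable $v$.
\end{lemma}
\begin{proof}
Let $d$ be the degree. The operator $x^\alpha\mapsto g(\alpha_v)x^\alpha$ commutes with dividing the coefficients by $\alpha!$. It maps $\prod_j(x_j+y_j)^d$ to
\[
\Big(\sum_i\binom di g(i)x_v^iy_v^{d-i}\Big)\prod_{j\ne v}(x_j+y_j)^d,
\]
which is Lorentzian by (F2) and (F3). Apply (F5).
\end{proof}

Fix a DL vector $X$ and a tree $\T$. The map $\alpha\mapsto(\alpha_{S_e})_{e\in\T}$ is a bijection from $\Z^n$ to $\Z^{\T}$, because its matrix is unitriangular when the vertices are ordered by distance from $0$. Let $f$ be the distribution of $(X_{S_e})_{e\in\T}$.

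\begin{lemma}\label{lem:treelc}
Fix $e_0\in\T$ and log-concave functions $g_e$ for $e\ne e_0$. Then the following function is log-concave:
\[
a(j)=\sum_{\beta:\ \beta_{e_0}=j}f(\beta)\prod_{e\ne e_0}g_e(\beta_e).
\]
\end{lemma}
\begin{proof}
After a shift, $X$ has a DL generating polynomial $q(x_0,\dots,x_n)$ of some degree $d$. Start with $q$ and $\T$. While the tree has more than one edge, choose a leaf $v$ whose edge $e=uv$ is not $e_0$. We maintain that, in the contribution of each original monomial $x^\alpha$, the exponent of a variable is the sum of $\alpha$ over that variable and those already merged into it. For $v$, these variables form one side of the edge $e$ in $\T$. So the exponent of $x_v$ is always $\beta_e$, or always $d-\beta_e$.

Multiply each term by $g_e(\beta_e)$, using Lemma~\ref{lem:mult} with $g_e$ or its reflection. Then set $x_v=x_u$, using (F4), and remove $v$ from the tree. When only $e_0$ remains, we have a bivariate DL polynomial with coefficient sequence $a$. Apply (F2).
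\end{proof}

\begin{proposition}\label{prop:weights}
For all log-concave probability distributions $\gamma_e$ and all $m\in\R^{\T}$,
\[
\cpc_m\Big(f(\beta)\prod_e\omega_{m_e}(\beta_e)\Big)\ge\cpc_m\Big(f(\beta)\prod_e\gamma_e(\beta_e)\Big).
\]
\end{proposition}
\begin{proof}
Replace $\gamma_e$ by $\omega_{m_e}$ one edge at a time. Consider the step for $e_0$, and fix the variables $t_e$, $e\ne e_0$, in the definition of capacity. Let $g_e(j)$ be the current weight on $e$ times $e^{t_e(j-m_e)}$; this is log-concave. With $a$ as in Lemma~\ref{lem:treelc}, the infimum over $t_{e_0}$ changes from $\cpc_{m_{e_0}}(a\gamma_{e_0})$ to $\cpc_{m_{e_0}}(a\omega_{m_{e_0}})$. By Lemma~\ref{lem:uni} it does not decrease. Now take the infimum over the remaining variables.
\end{proof}

The induction on one coordinate at a time follows Gurvits \cite{Gur08}. For the star, with geometric weights $\gamma_e$ and integer $m$, the proposition is the bound of \cite{BLP23} that depends on $\kappa$ alone. The gain comes from fitting both the tree and the weights to $X$.

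\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Let $m_e=\E[X_{S_e}]$ and $h=\sum_eH(X_{S_e})$. Let $\gamma_e$ be the distribution of $X_{S_e}$, which is log-concave by Lemma~\ref{lem:treelc} with constant weights. For every $t$, Jensen's inequality gives
\[
\E\Big[\prod_e\gamma_e(X_{S_e})\,e^{t_e(X_{S_e}-m_e)}\Big]\ge e^{-h}.
\]
By Proposition~\ref{prop:weights}, the function $F=f\prod_e\omega_{m_e}$ has $\cpc_m(F)\ge e^{-h}>0$. So $F$ has a typical distribution $\nu$ at $m$. Its $e$-th marginal is supported on $\{\lfloor m_e\rfloor,\lceil m_e\rceil\}$ and has mean $m_e$, so it equals $\omega_{m_e}$. By Lemma~\ref{lem:typical} and subadditivity of entropy,
\[
-h\le\log\cpc_m(F)=\E_\nu[\log f]-\sum_eH(\omega_{m_e})+H(\nu)\le\E_\nu[\log f].
\]
Let $\beta^*=(\kappa_{S_e})_e$. Since $|m_e-\beta^*_e|<1$, the $e$-th coordinate differs from $\beta^*_e$ with $\nu$-probability exactly $|m_e-\beta^*_e|$. A union bound gives $\nu(\beta^*)\ge\epsilon$. As $\log f\le0$, we conclude that $-h\le\epsilon\log f(\beta^*)=\epsilon\log\Prob[X=\kappa]$.
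\end{proof}

\subsection{Choosing the Tree}

\begin{lemma}\label{lem:laplace}
Let $X$ be a stable or network vector, and set $X_0=-X_{[n]}$. The weights $w_{uv}=-\Cov(X_u,X_v)$, for $u\ne v$ in $\{0,\dots,n\}$, are non-negative. The covariance $\Sigma$ is their Laplacian with row and column $0$ deleted, and $\Var X_S=w(\delta S)$.
\end{lemma}
\begin{proof}
For a network vector, $w_{uv}$ is the total variance of the arcs between $u$ and $v$. For a stable vector, let $q$ be the homogenized generating polynomial, which is real stable by (F1). Factoring $q$ in $x_u$ shows that $\im(\partial_uq/q)\le0$ when all variables are in the upper half-plane. By continuity this persists when $x_v=1+is$ with $s>0$ small and the other variables equal $1$. Hence $\Cov(X_u,X_v)=\partial_v\partial_u\log q(\mathbf1)\le0$. The other claims follow from $\sum_{v=0}^nX_v=0$.
\end{proof}

Adding $\lambda$ to each weight $w_{0i}$ gives weights $w^\lambda$. By the matrix-tree theorem,
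\begin{equation}\label{eq:mtt}
\tau(w^\lambda)=\det(\lambda I+\Sigma).
\end{equation}

\begin{lemma}\label{lem:goodtree}
For any weights $w$ on $n+1$ vertices with $\tau(w)>0$, there is a tree $\T$ on these vertices with
\[
\prod_{e\in\T}w(\delta S_e)\le2^n\tau(w).
\]
\end{lemma}
\begin{proof}
The statement does not depend on which vertex is called $0$. We use induction on $n$, the case $n=0$ being trivial. The degrees in a spanning tree sum to $2n$, so some vertex $v$ has expected degree at most $2$ in the random tree of \eqref{eq:ust}. That is, $\sum_uw_{uv}\tau(w/uv)\le2\tau(w)$. Since $\sum_uw_{uv}=d_v$, some $u\neq v$ satisfies
\[
d_v\,\tau(w/uv)\le2\tau(w).
\]
Take the tree given by induction for $w/uv$, call the merged vertex $u$, and attach $v$ to it as a leaf. The old edges keep their cut weights, and the new edge has cut weight $d_v$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
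Suppose first that $X$ is stable or has bounded arc variables, so that it is a DL vector. Take the tree of Lemma~\ref{lem:goodtree} for $w^{1/12}$. For non-empty $S\subseteq[n]$ we have $w^{1/12}(\delta S)\ge\Var X_S+\frac1{12}$. By Theorem~\ref{thm:tree}, \eqref{eq:massey} and \eqref{eq:mtt},
\[
\Prob[X=\kappa]^{-2}\le\prod_{e\in\T}e^{2H(X_{S_e})}\le(4\pi e)^n\det\big(\tfrac1{12}I+\Sigma\big)\le36^n\det(I+\Sigma).
\]
Unbounded arc variables are handled by truncation in Appendix~\ref{app:trunc}.
\end{proof}

\subsection{The Upper Bound for Stable Vectors}

The reflection argument in the next lemma comes from work on central limit theorems and zero-free regions by Michelen and Sahasrabudhe \cite{MS19}; see also \cite{EF21}.

\begin{lemma}\label{lem:strip}
Let $X$ be a stable vector with covariance $\Sigma$. Let $\theta\in\R^n$ with $\|\theta\|_\infty\le\pi/4$, and put $V=\theta^\top\Sigma\theta$. Then
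\[
\big|\E[e^{i\theta\cdot X}]\big|\le e^{-2V/\pi^2}\qquad\text{and}\qquad\E\big[e^{\theta\cdot(X-\E X)}\big]\le e^{2V}.
\]
\end{lemma}
\begin{proof}
Let $q$ be the homogenized generating polynomial. It is real stable and homogeneous, so it has no zero with all coordinates in the open right half-plane. Hence
\[
M(z)=\E[e^{z\theta\cdot X}]=q(1,e^{z\theta_1},\dots,e^{z\theta_n})
\]
has no zero with $|\im z|<2$. Let $\phi=\log M$ on this strip, with $\phi(0)=0$, and let $u=\re\phi$. Note that $\phi$ is real on $\R$ and $\phi''(0)=V$.

We claim that $\im\phi'\ge0$ for $0<\im z<1$. Fix $0<b<1$ and consider the harmonic function
\[
h(x+iy)=u(x+iy)-u(x+i(2b-y)),\qquad0\le y\le b.
\]
It vanishes for $y=b$. It is non-negative for $y=0$, because $|M(x+2ib)|\le M(x)$. It tends to $0$ uniformly as $|x|\to\infty$, because a single exponential then dominates $M$. So $h\ge0$ by the minimum principle, and $\partial_yh\le0$ at $y=b$. This derivative equals $-2\im\phi'(x+ib)$, which proves the claim.

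Define $G$ on $\mathbb C\setminus(-\infty,0]$ by $G(e^{\pi z})=\phi'(z)$, $|\im z|<1$. Then $\im G\ge0$ on the upper half-plane and $G$ is real on $(0,\infty)$. The Nevanlinna representation gives a real $c_0$, a constant $c_1\ge0$ and a non-negative measure $\rho$ on $[0,\infty)$ with
\[
G(\zeta)=c_0+c_1\zeta+\int\Big(\frac s{1+s^2}-\frac1{\zeta+s}\Big)d\rho(s).
\]
In particular $G'(\zeta)=c_1+\int(\zeta+s)^{-2}d\rho(s)$, and $G'(1)=V/\pi$. For $0<y<1$,
\[
\im\phi'(iy)=\sin(\pi y)\Big(c_1+\int\frac{d\rho(s)}{|e^{i\pi y}+s|^2}\Big)\ge\sin(\pi y)\,\frac V\pi.
\]
Thus $u(i)=-\int_0^1\im\phi'(iy)\,dy\le-2V/\pi^2$, which is the first bound.

Since $G'$ is non-increasing on $(0,\infty)$, we also have $\phi''(x)=\pi e^{\pi x}G'(e^{\pi x})\le e^{\pi x}V$ for $x\ge0$. The second bound follows from
\[
\phi(1)-\phi'(0)\le V\int_0^1(1-x)e^{\pi x}dx=V\,\frac{e^\pi-1-\pi}{\pi^2}\le2V.\qedhere
\]
\end{proof}

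\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main} for stable vectors]
We use Esseen's smoothing argument. Let $a=\pi/4$ and $K(\theta)=a^{-n}\prod_j(1-|\theta_j|/a)_+$. The Fourier transform of $K$ is non-negative and equals $1$ at the origin. Therefore
\[
\Prob[X=\alpha]\le\E\int K(\theta)e^{i\theta\cdot(X-\alpha)}d\theta\le\int K(\theta)\,\big|\E[e^{i\theta\cdot X}]\big|\,d\theta.
\]
By Lemma~\ref{lem:strip} and $(1-|s|)_+\le e^{-s^2}$, this is at most
\[
a^{-n}\int_{\R^n}\exp\Big(-\frac{\|\theta\|_2^2}{a^2}-\frac2{\pi^2}\theta^\top\Sigma\theta\Big)d\theta=\frac{\pi^{n/2}}{\sqrt{\det(I+\Sigma/8)}}\le\frac{(8\pi)^{n/2}}{\sqrt{\det(I+\Sigma)}}.
\]
Finally, $8\pi<36$.
\end{proof}

\subsection{The Upper Bound for Network Vectors}

\begin{lemma}\label{lem:leaf}
Let $w$ be weights on $n+1\ge2$ vertices with $\tau(w)>0$, and let $T$ be the random tree of \eqref{eq:ust}. Either some edge lies in $T$ with probability at least $1/5$, or some vertex is a leaf of $T$ with probability at least $1/5$.
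\end{lemma}
\begin{proof}
Work in the simple graph of pairs with positive weight. By the transfer current theorem \cite{BP93}, there is an orthogonal projection $P$ of rank $n$, indexed by the edges, such that
\[
\E\big[s^{|T\cap F|}\big]=\det\big(I+(s-1)P_F\big)
\]
for every edge set $F$, where $P_F$ is the principal submatrix. In particular $P_{ee}=\Prob[e\in T]$. Suppose that all $P_{ee}<1/5$.

Let $P_v$ be the submatrix on the edges at $v$. Since $v$ is never isolated, $1$ is an eigenvalue of $P_v$. Remove one copy of it, and call the remaining eigenvalues $\lambda_{v,i}\in[0,1]$. Then $v$ is a leaf with probability $\prod_i(1-\lambda_{v,i})$. Every edge has two endpoints and distinct edges share at most one, so
\[
\sum_v\tr P_v=2n,\qquad\sum_v\tr P_v^2\le\sum_{e,e'}P_{ee'}^2+\sum_eP_{ee}^2\le n+\frac n5.
\]
Subtracting the removed eigenvalues gives $\sum_{v,i}(\lambda_{v,i}+2\lambda_{v,i}^2)\le\frac75n-3$. So some $v$ has $\sum_i(\lambda_{v,i}+2\lambda_{v,i}^2)\le\frac75$. For this $v$ all $\lambda_{v,i}\le\frac34$, and on $[0,\frac34]$ we have $1-\lambda\ge e^{-\lambda-2\lambda^2}$. Hence $v$ is a leaf with probability at least $e^{-7/5}>1/5$.
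\end{proof}

Write $Q(X)=\max_\alpha\Prob[X=\alpha]$. A log-concave integer random variable $V$ satisfies
\begin{equation}\label{eq:bmm}
Q(V)^2\,\Var V\le1;
\end{equation}
indeed $Q(V)\le2/\sqrt{1+4\Var V}$ by \cite[Thm.~1.1]{BMM22}.

\begin{lemma}\label{lem:network}
A network vector $X\in\Z^n$, with weights $w$ as in Lemma~\ref{lem:laplace}, satisfies $Q(X)^2\,\tau(w)\le5^n$.
\end{lemma}
\begin{proof}
Including the coordinate $X_0$ does not change $Q(X)$, so all $n+1$ vertices play the same role. We use induction on $n$. The cases $n=0$ and $\tau(w)=0$ are trivial. Otherwise apply Lemma~\ref{lem:leaf} and \eqref{eq:ust}.

Suppose that $w_{uv}\tau(w/uv)\ge\tau(w)/5$. Let $V$ be the net flow from $u$ to $v$, which is log-concave with variance $w_{uv}$. Let $X'$ be the network vector obtained by merging $u$ and $v$; it depends only on the other arcs. The event $X=\alpha$ prescribes $X'$, and given the other arcs it prescribes $V$. So $Q(X)\le Q(V)Q(X')$. By \eqref{eq:bmm} and induction,
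\[
Q(X)^2\le\frac{5^{n-1}}{w_{uv}\tau(w/uv)}\le\frac{5^n}{\tau(w)}.
\]

Suppose instead that $d_v\tau(w-v)\ge\tau(w)/5$. The variable $X_v$ is log-concave with variance $d_v$, and depends only on the arcs at $v$. Let $X'$ be the network vector obtained by deleting $v$ and these arcs. The event $X=\alpha$ prescribes $X_v$, and given the arcs at $v$ it prescribes $X'$. So $Q(X)\le Q(X_v)Q(X')$, and
\[
Q(X)^2\le\frac{5^{n-1}}{d_v\tau(w-v)}\le\frac{5^n}{\tau(w)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main} for network vectors]
For each $i\in[n]$, add an independent arc from $i$ to $0$ that carries $j\ge0$ with probability $2^{-j-1}$. Its variance is $2$, so the new network vector $X'$ has weights $w^\lambda$ with $\lambda=2$. All new arcs carry zero with probability $2^{-n}$. By Lemma~\ref{lem:network} and \eqref{eq:mtt},
\[
Q(X)^2\le4^nQ(X')^2\le\frac{20^n}{\det(2I+\Sigma)}\le\frac{36^n}{\det(I+\Sigma)}.\qedhere
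\]
\end{proof}

\subsection{Examples and Tightness}

The first example shows that both sides of \eqref{eq:gurvits} can be wrong by an unbounded factor at once. It also shows that trees other than the star are needed.

\begin{example}
For even $n$, let $p=\prod_{i=1}^{n/2}\big(\frac{x_{2i-1}+x_{2i}}2\big)^{2k}$ and $\kappa=(k,\dots,k)$. Then $\cpc_\kappa(p)=1$, and $p_\kappa\sim(\pi k)^{-n/4}$ as $k\to\infty$. The lower bounds of \eqref{eq:gurvits} and Theorem~\ref{thm:gkl} have order $k^{-n/2}$, and so does that of Theorem~\ref{thm:tree} for the star. Here $\det(I+\Sigma_\kappa)=(1+k)^{n/2}$, so Corollary~\ref{cor:coeff} gives the right order.
\end{example}

\begin{example}\label{ex:exp}
The real-rooted polynomials $x(1+x)^2/4$ and $(1+6x+x^2)^2/64$ both generate distributions with mean $2$ and variance $1/2$. Their coefficients of $x^2$ are $1/2$ and $19/32$. Multiply $n$ copies of each in separate variables. At $\kappa=(2,\dots,2)$ the two products have the same capacity and the same $\Sigma_\kappa$, but their coefficients differ by a factor $(19/16)^n$. So the error in Corollary~\ref{cor:coeff} must be exponential, although we have not optimized the base $6$.
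\end{example}

Two questions remain open. We do not know whether Theorem~\ref{thm:main} holds, with some constant in place of $6$, for all DL vectors; their covariance matrices need not be Laplacians. We also do not know whether the dependence on $\epsilon$ in Corollary~\ref{cor:matroid} can be improved to $\epsilon^{O(n)}$, as in the stable case.

\appendix

\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:typical}}\label{app:typical}

Let $f_\Phi$ be the restriction of $f$ to $\Phi$. Since $m$ is in the relative interior of $\Phi$, the infimum defining $\cpc_m(f_\Phi)$ is attained at some $t$. The gradient vanishes there, so the corresponding tilt $\nu$ of $f_\Phi$ has mean $m$.

Choose $\xi$ such that $\xi\cdot(\alpha-m)$ is zero on $\Phi$ and negative on the rest of the support of $f$. As $s\to\infty$, the tilts of $f$ by $t+s\xi$ converge to $\nu$, and the sum defining capacity converges to $\cpc_m(f_\Phi)$. Since $f\ge f_\Phi$, it follows that $\cpc_m(f)=\cpc_m(f_\Phi)$. This gives the formula for $\nu$. Taking its logarithm and averaging over $\nu$ gives the entropy identity.

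\subsection{Unbounded Arc Variables}\label{app:trunc}

Let $Y$ be a non-constant log-concave integer variable with mean $z$. For large $R$, the point $z$ is interior to the convex hull of the support of $Y$ within $[-R,R]$. So there is a variable $Y^R$ with mean $z$ whose distribution is proportional to $\Prob[Y=j]e^{s_Rj}$ on $|j|\le R$, for some real $s_R$. It is log-concave.

The tails of $Y$ decay exponentially. For small fixed $s>0$, the means of the truncated tilts by $\pm s$ therefore converge to the means of the untruncated tilts, which lie strictly on either side of $z$. Hence $s_R\to0$. By dominated convergence, $Y^R\to Y$ in total variation and $\Var Y^R\to\Var Y$.

Doing this on every unbounded arc gives network vectors $X^R$ with bounded arc variables and mean exactly $\kappa$. Their covariance matrices converge to $\Sigma$, and $\Prob[X^R=\kappa]\to\Prob[X=\kappa]$. So the lower bound of Theorem~\ref{thm:main} passes to the limit.

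\end{document}
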